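\documentclass[12pt,a4paper]{amsart}

\usepackage{amsmath,amssymb}

\title{The Tree Property, Squares, and Stationary Reflection at
$\aleph_{\omega+1}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\de}{\delta}
\newcommand{\ka}{\kappa}
\newcommand{\la}{\lambda}
\newcommand{\st}{\mid}
\newcommand{\forces}{\Vdash}
\newcommand{\restr}{\!\upharpoonright\!}
\newcommand{\bv}[1]{[\![#1]\!]}

\newcommand{\bbA}{\mathbb{A}}
\newcommand{\bbB}{\mathbb{B}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbS}{\mathbb{S}}
\newcommand{\bbT}{\mathbb{T}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\calU}{\mathcal{U}}

\DeclareMathOperator{\Cof}{Cof}
\DeclareMathOperator{\Col}{Col}
\DeclareMathOperator{\cf}{cf}
\DeclareMathOperator{\crit}{cp}
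\DeclareMathOperator{\ot}{ot}
\DeclareMathOperator{\SR}{SR}
\DeclareMathOperator{\ITP}{ITP}
\newcommand{\AP}{\mathrm{AP}}
\newcommand{\Lim}{\mathrm{Lim}}
\newcommand{\usq}{\square^{\mathrm{unc}}}

\newtheorem{thm}{Theorem}
\newtheorem{defn}[thm]{Definition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}

\begin{document}

\begin{abstract}
We show that the tree property at $\aleph_{\omega+1}$ is compatible with
approachability and with stationary reflection.
Indeed it holds, even in the strong form ITP, in Magidor's model, where
$\omega$ many supercompact cardinals are collapsed to become the $\aleph_n$.
It continues to hold after we add a square sequence at every $\aleph_n$,
together with one at $\aleph_\omega$ that coheres at all points of
uncountable cofinality.
Hence it is consistent with the GCH that $\square_\al$ holds for every infinite
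cardinal $\al\neq\aleph_\omega$ while there is no
$\aleph_{\omega+1}$-Aronszajn tree.
Finally, we show that the narrow system property fails in the model with
squares, and so is not a consequence of the tree property.
\end{abstract}

\maketitle

\section{Introduction}

A theorem of Magidor and Shelah~\cite{MS} says that the successor of a singular
limit of strongly compact cardinals has the tree property.
They also obtained the tree property at $\aleph_{\omega+1}$, from a hypothesis
in the region of a huge cardinal.
Sinapova~\cite{Sin} reduced the hypothesis to $\omega$ many supercompact
cardinals, Neeman~\cite{Nee} did the same using only L\'evy collapses, and
Hachtman and Sinapova~\cite{HS} strengthened the conclusion to the
super tree property, ITP.
These constructions share a device, which is still in use in recent work such
as~\cite{Adk}: a carefully chosen singular cardinal is made countable, so that
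its successor becomes $\aleph_1$.

The older way to bring compactness down to $\aleph_{\omega+1}$ is simply to
collapse $\omega$ many supercompact cardinals to become the $\aleph_n$.
Magidor~\cite{Mag} proved that every stationary subset of $\aleph_{\omega+1}$
reflects in the resulting model.
Whether reflection and the tree property can hold together at
$\aleph_{\omega+1}$ has remained open; see \cite[Question~11.3]{LH}.
Fontanella and Magidor~\cite{FM} combined them at $\aleph_{\omega^2+1}$, in a
model where the approachability property fails.
That route is closed at $\aleph_{\omega+1}$, since by a theorem of Shelah
\cite[Corollary~3.41]{Eis} reflection there implies approachability when
$\aleph_\omega$ is a strong limit.
At double successors the tree property, reflection and approachability are
independent~\cite{CFMRS}, but we know of no published model in which the
successor of a singular cardinal has both the tree property and
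approachability.

In this article we show that $\aleph_{\omega+1}$ has the tree property, and
even satisfies ITP, in Magidor's model itself (Theorem~\ref{magidor}).
So, relative to $\omega$ many supercompact cardinals, the tree property at
$\aleph_{\omega+1}$ is consistent with the GCH, approachability and
stationary reflection.

Approachability is a weak form of square, and one may ask how much more of
square the tree property will tolerate.
Brooke-Taylor and Friedman~\cite{BTF} answered the corresponding question for
subcompact cardinals, by forcing square wherever those cardinals permit it.
At $\aleph_\omega$, Cummings, Foreman and Magidor~\cite{CFM03} showed that
$\square_{\aleph_n}$ can hold for all $n$ while $\square_{\aleph_\omega}$ fails.
Krueger~\cite{Kru} arranged in addition that there is no good scale, and
Levine and Mildenberger~\cite{LM} arranged instead that all scales are good
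but the weak square $\square^*_{\aleph_\omega}$ fails.
The failure of weak square only says that there is no \emph{special}
$\aleph_{\omega+1}$-Aronszajn tree.
From our larger hypothesis we rule out all such trees, while having
approachability, $\square_{\aleph_n}$ for all $n$, and the whole of
$\square_{\aleph_\omega}$ apart from coherence at points of countable
cofinality (Theorem~\ref{squares}).
Square may then be added at all larger cardinals as well
(Corollary~\ref{everywhere}).

Proofs of the tree property at $\mu^+$ for singular $\mu$ follow the two steps
of~\cite{MS}.
One first cuts the tree down to a \emph{narrow system}, whose levels have a
fixed size below $\mu$, and then shows that narrow systems have cofinal
branches.
It is the first step that has required the special choice of $\aleph_1$.
An embedding added by countably closed forcing does produce a narrow system,
but on a set of levels that need not belong to the ground model.
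Our main new observation, Lemma~\ref{values}, is that below a suitable
condition all the relevant statements about the embedding have fewer than $\mu$
Boolean values between them.
A single condition therefore works for cofinally many levels.
The same lemma carries us through the second step without any appeal to narrow
systems in general.
This is essential: we show in Section~\ref{narrow} that the model with squares
contains a narrow system with no cofinal branch, which answers a question of
Lambie-Hanson \cite[Question~11.1]{LH}.

\section{Preliminaries}\label{prelims}

We use the notation $H_\chi$, $\Lim$, $\Cof(\rho)$, $\ot(C)$ and $\lim(C)$ as
in~\cite{BTF}, and write $\crit(j)$ for the critical point of $j$.
A partial order is \emph{${<}\theta$-closed} if its descending sequences of
length less than $\theta$ have lower bounds, and \emph{$\sigma$-closed} if it is
${<}\omega_1$-closed.
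For strategic closure, master conditions and the lifting of embeddings we
refer to~\cite{Cum}.

\begin{defn}
Let $\al$ be an infinite cardinal, and for each $\be\in\al^+\cap\Lim$ let
$C_\be$ be a club in $\be$ of order type at most $\al$.
This sequence \emph{coheres at $\ga$} if $C_\be\cap\ga=C_\ga$ whenever
$\ga\in\lim(C_\be)$.
The principle $\square_\al$ asserts that some such sequence coheres at every
$\ga$, and $\usq_\al$ asserts that some such sequence coheres at every $\ga$ of
uncountable cofinality.
\end{defn}

\begin{defn}
For regular $\rho<\la$, we write $\SR(\la,\rho)$ if every stationary
$S\subseteq\la\cap\Cof(\rho)$ \emph{reflects}, meaning that $S\cap\de$ is
stationary in $\de$ for some $\de<\la$ of uncountable cofinality.
\end{defn}

Observe that $\usq_\al$ refutes $\SR(\al^+,\rho)$ for every uncountable regular
$\rho\leq\al$.
Indeed, $\ot(C_\be)$ is constant on some stationary
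$S\subseteq\al^+\cap\Cof(\rho)$, and by coherence no $C_\de$ has two limit
points in $S$.

\begin{defn}
The \emph{approachability property} $\AP_\mu$ holds if there are a sequence
$\langle a_\xi\st\xi<\mu^+\rangle$ and a club of ordinals $\de<\mu^+$, each
of which has a cofinal subset of order type $\cf(\de)$ whose proper initial
segments all belong to $\{a_\xi\st\xi<\de\}$.
\end{defn}

Clearly $\AP_\mu$ passes to cofinality-preserving extensions.

We next recall the super tree property, in the formulation of
Wei{\ss}~\cite{Wei}.

\begin{defn}\label{ITP}
Let $\la$ be regular and $\Lambda\geq\la$.
A \emph{list} on $\calP_\la\Lambda$ is a sequence
$d=\langle d_x\st x\in\calP_\la\Lambda\rangle$ with $d_x\subseteq x$.
Its \emph{level} at $x$ is
\[
T_x=\{d_y\cap x\st x\subseteq y\in\calP_\la\Lambda\},
\]
and $d$ is \emph{thin} if $|T_x|<\la$ for a club of $x$.
A set $b\subseteq\Lambda$ is an \emph{ineffable branch} if $d_x=b\cap x$ for
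stationarily many $x$.
We write $\ITP(\la)$ if for every $\Lambda\geq\la$, every thin list on
$\calP_\la\Lambda$ has an ineffable branch.
\end{defn}

The case $\Lambda=\la$ already implies the \emph{tree property} at $\la$:
every tree of height $\la$ with levels of size less than $\la$ has a
cofinal branch.

Our large cardinal hypotheses will be used through generic embeddings.
Only restrictions of these embeddings to sets will matter, so there is no
difficulty in referring to them in the forcing language.

\begin{defn}\label{emb}
Let $\la$ be a fixed regular cardinal, and let $\rho<\la\leq\nu$ be cardinals.
A \emph{$(\rho,\nu)$-embedding} in a generic extension $V[H]$ is an elementary
$j:V\to M$, with $M\subseteq V[H]$ transitive, such that $\crit(j)>\rho$,
$j(\la)>\nu$ and $j``\nu\in M$.
\end{defn}

The usual derivation of reflection from such an embedding is as follows.

\begin{lemma}\label{reflect}
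Let $S\subseteq\la\cap\Cof(\rho)$.
Suppose that in some generic extension there is a $(\rho,\la)$-embedding,
$\cf(\la)>\omega$, and $S$ is stationary.
Then $S$ reflects in $V$.
\end{lemma}
\begin{proof}
Let $j:V\to M$ be the embedding and let $\de=\sup(j``\la)$.
As $j``\la\in M$ has order type $\la<j(\la)$, we have $\de<j(\la)$,
and $\de$ has uncountable cofinality.
If $c\in M$ is a club in $\de$, then in the extension there is a club of
$\al<\la$ such that $\sup(j``\al)\in\lim(c)$.
For such an $\al$ in $S$ we have $j(\al)=\sup(j``\al)\in c\cap j(S)$.
So $j(S)$ reflects in $M$, and we conclude by elementarity.
\end{proof}

Finally we quote two facts about closed forcing.

\begin{fact}[{Absorption; see \cite{Mag} and \cite[Section~14]{Cum}}]
\label{absorb}
Let $\theta<\ka<\ka'$ be regular, with $\ka'$ inaccessible, and let $\bbB$ be
${<}\theta$-closed and of size less than $\ka'$.
Then $\Col(\theta,[\ka,\ka'))$ and $\bbB\times\Col(\theta,[\ka,\ka'))$ have
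isomorphic Boolean completions.
\end{fact}

\begin{fact}[{Shelah \cite{She}; see also \cite[Section~3]{Eis}}]\label{APpres}
If $\AP_\mu$ holds and $\rho<\mu$ is regular, then ${<}\rho^+$-closed forcing
preserves stationary subsets of $\mu^+\cap\Cof(\rho)$.
\end{fact}

\section{The tree property}\label{trees}

Throughout this section $\mu$ is a singular strong limit cardinal of cofinality
$\omega$, and $\la=\mu^+$.
For Magidor's model it would be enough to consider $\sigma$-closed forcing,
but to accommodate squares we need a wider class.

\begin{defn}\label{Baire}
A partial order $\bbQ$ is \emph{$\mu$-Baire} if for all large regular $\chi$
there is a club of $N\in\calP_\la H_\chi$ with the following property.
Whenever $p\in\bbQ\cap N$, and $D_m\subseteq\bbQ\cap N$ is dense below $p$ in
the order $\bbQ\cap N$ for each $m<\omega$, there is a $q\leq p$ in $\bbQ$
that extends a member of every $D_m$.
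\end{defn}

We stress that the sets $D_m$ need not belong to $N$.
Every $\sigma$-closed partial order is $\mu$-Baire, and so is the part of a
$\mu$-Baire partial order below any condition.

Fix $\Lambda\geq\la$, write $\calP$ for $\calP_\la\Lambda$, and fix a thin
list $d$ on $\calP$.
Let $E\subseteq\calP$ be a club such that $|T_x|\leq\mu$ for all $x\in E$.
By a \emph{branch} we mean a set $b\subseteq\Lambda$ with $b\cap x\in T_x$ for
all $x\in E$, or equivalently for cofinally many $x\in E$.
For $x\subseteq y$ in $E$ and $A\subseteq T_x$, let
\[
A^{x,y}=\{s\in T_y\st s\cap x\in A\}.
\]
In a generic extension, we call $\langle U_x\st x\in E\rangle$ a
\emph{coherent family} if
\begin{itemize}
\item $U_x$ is an ultrafilter on the algebra of ground model subsets of $T_x$,
\item $U_x$ contains a piece of every partition of $T_x$ that lies in $V$ and
is countable there, and
\item for $x\subseteq y$ in $E$ and $A\subseteq T_x$ in $V$, we have
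$A\in U_x$ if and only if $A^{x,y}\in U_y$.
\end{itemize}
In what follows we identify conditions with their images in the
Boolean completion.

\begin{lemma}\label{values}
Suppose $\bbQ$ is $\mu$-Baire and forces that
$\langle\dot U_x\st x\in E\rangle$ is a coherent family.
Then for densely many $p\in\bbQ$, the set
\[
\mathcal V_p=\{p\wedge\bv{A\in\dot U_x}\st x\in E,\ A\subseteq T_x\}
\]
has cardinality less than $\mu$.
\end{lemma}
\begin{proof}
Suppose instead that $|\mathcal V_p|\geq\mu$ for every $p\leq p_0$.
Take $N\prec H_\chi$ as in Definition~\ref{Baire} such that $\mu\subseteq N$
and $N$ contains $\mu$, $\bbQ$, $p_0$ and the function
$(x,A)\mapsto\bv{A\in\dot U_x}$.
Since $|N|=\mu$, there is a $y\in E$ with $N\cap\Lambda\subseteq y$.
Every $x\in E\cap N$ is a subset of $N$, and hence of $y$.
Partition $T_y$ into sets $Z_m$ for $m<\omega$, each of size less than $\mu$,
and let
\[
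D_m=\{q\in\bbQ\cap N\st q\forces Z_m\notin\dot U_y\}.
\]

We claim that $D_m$ is dense below $p_0$ in $\bbQ\cap N$.
Let $p\leq p_0$ be in $N$.
By elementarity $N$ contains a sequence
$\langle(x_\xi,A_\xi)\st\xi<\mu\rangle$ for which the values
$p\wedge\bv{A_\xi\in\dot U_{x_\xi}}$ are pairwise distinct.
All of its terms lie in $N$, so we may form the sets
$A'_\xi=(A_\xi)^{x_\xi,y}$.
As $2^{|Z_m|}<\mu$, there are $\xi\neq\zeta$ such that
\[
A'_\xi\cap Z_m=A'_\zeta\cap Z_m.
\]
The values corresponding to $\xi$ and $\zeta$ are distinct, so some $q\leq p$
forces that exactly one of $A_\xi\in\dot U_{x_\xi}$ and
$A_\zeta\in\dot U_{x_\zeta}$ holds.
This property of $q$ does not mention $y$, and by elementarity we may take
$q\in N$.
By coherence, $q$ forces that the symmetric difference of $A'_\xi$ and
$A'_\zeta$ belongs to $\dot U_y$.
That set is disjoint from $Z_m$, so $q\in D_m$, as claimed.

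Now some condition extends a member of every $D_m$.
It forces that $\dot U_y$ contains none of the $Z_m$, which is absurd.
\end{proof}

We draw two consequences.
For $\sigma$-closed forcing and $\la$-trees, the second is due to Magidor and
Shelah~\cite{MS}.

\begin{lemma}\label{conseq}
Let $\bbQ$ be $\mu$-Baire.
\begin{enumerate}
\item\label{small}
If $\bbQ$ forces that $\langle\dot U_x\st x\in E\rangle$ is a coherent family,
then there are in $V$ a condition $q$, an infinite cardinal $\rho<\mu$,
a cofinal $I\subseteq E$, and sets $L_x\subseteq T_x$ of size at most $\rho$,
such that $q\forces L_x\in\dot U_x$ for all $x\in I$.
\item\label{nobranch}
Forcing with $\bbQ$ adds no new branch.
\end{enumerate}
\end{lemma}
\begin{proof}
Note that whenever $E$ is divided into at most $\mu$ pieces, one of them is
cofinal in $\calP$.

\ref{small}.
Take $p$ with $|\mathcal V_p|<\mu$.
Each $T_x$ is a countable union of sets of size less than $\mu$, so we may
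choose $L_x\subseteq T_x$ of size less than $\mu$ with
$p\wedge\bv{L_x\in\dot U_x}\neq0$.
This value and the cardinality of $L_x$ are both constant on some cofinal
$I\subseteq E$, and any $q$ below the constant value is as required.

\ref{nobranch}.
Suppose $p_0$ forces that $\dot b$ is a branch.
Below $p_0$, the principal ultrafilters at the points $\dot b\cap x$ form a
coherent family.
Take $p\leq p_0$ with $|\mathcal V_p|<\mu$ for this family, and choose
$s_x\in T_x$ with $p\wedge\bv{\dot b\cap x=s_x}\neq0$.
This value is constant on some cofinal $I\subseteq E$, and any condition below
it forces $\dot b=\bigcup_{x\in I}s_x$.
\end{proof}

We can now give our criterion for the tree property.
Once Lemma~\ref{conseq} is available, the argument follows the outline of
Hachtman and Sinapova's proof of ITP at the successor of a limit of
supercompact cardinals \cite[Section~3]{HS}.

\begin{thm}\label{criterion}
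Let $\mu$ be a singular strong limit cardinal of cofinality $\omega$ and let
$\la=\mu^+$.
Suppose that for all infinite cardinals $\rho<\mu$ and $\nu\geq\la$ there is a
$\mu$-Baire partial order which adds no new $\rho$-sequences of ordinals and
forces that there is a $(\rho,\nu)$-embedding.
Then $\ITP(\la)$ holds.
\end{thm}
\begin{proof}
Let $\calP$, $d$ and $E$ be as above, and let $\nu=|\calP|$.
Take a $\mu$-Baire $\bbQ$ that adds an $(\omega,\nu)$-embedding $j:V\to M$.
In $M$, the set $j``\calP$ has size less than $j(\la)$, so
$z=\bigcup j``\calP$ belongs to $j(\calP)$.
Moreover $z\in j(E')$ for every club $E'\subseteq\calP$ in $V$, since $z$ is
the union of $j``E'$, which in $M$ is a directed subset of $j(E')$ of size
less than $j(\la)$.
Let $d^*=j(d)_z$.
For $x\in E$ we have $d^*\cap j(x)\in j(T_x)$, and the ultrafilters
\[
U_x=\{A\in V\st A\subseteq T_x\text{ and }d^*\cap j(x)\in j(A)\}
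\]
form a coherent family.
Let $q$, $\rho$, $I$ and $L=\langle L_x\st x\in I\rangle$ be given by
Lemma~\ref{conseq}(\ref{small}).
In $V$, define $F=\langle F_x\st x\in E\rangle$ by
\[
F_x=\{A\subseteq T_x\st q\forces A\in\dot U_x\}.
\]
These are proper filters, $L_x\in F_x$ for $x\in I$, and for $x\subseteq y$ in
$E$ we have $A\in F_x$ if and only if $A^{x,y}\in F_y$.

We claim that in $V$ there are a set $B$ of at most $\rho$ branches and an
$x_0\in\calP$ such that
\begin{equation}\label{large}
B_x:=\{b\cap x\st b\in B\}\in F_x
\quad\text{whenever }x_0\subseteq x\in I.
\end{equation}
To see this, pass to a second $\mu$-Baire extension of $V$, which has no new
$\rho$-sequences and contains a $(\rho,\nu)$-embedding $i:V\to M'$.
Choose $w\in i(I)$ with $w\supseteq\bigcup i``\calP$, and let $L^*=i(L)_w$.
Since $\crit(i)>\rho$, we have $|L^*|\leq\rho$, and $i(L_x)=i``L_x$ for all
$x\in I$.
By the coherence of $i(F)$, for each $x\in I$ the set
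\[
Y_x=\{s\in L^*\st s\cap i(x)\in i(L_x)\}
\]
belongs to $i(F)_w$.
For $s\in L^*$ let $b_s=\{\al<\Lambda\st i(\al)\in s\}$.
If $s\in Y_x$, then $s\cap i(x)=i(u)$ for some $u\in L_x$, and necessarily
$u=b_s\cap x$.

Call $s\in L^*$ \emph{persistent} if $s\in Y_x$ for cofinally many $x\in I$.
In that case $b_s$ is a branch, and so lies in $V$ by
Lemma~\ref{conseq}(\ref{nobranch}).
For every other $s\in L^*$, choose $x_s\in\calP$ such that $s\notin Y_x$
whenever $x_s\subseteq x\in I$.
As no $\rho$-sequences were added, the set
$B=\{b_s\st s\text{ is persistent}\}$ lies in $V$ and has size at most $\rho$
there, and the union $x_0$ of the sets $x_s$ belongs to $\calP$.
Suppose $x_0\subseteq x\in I$.
Then every $s\in Y_x$ is persistent, and so satisfies
$s\cap i(x)=i(b_s\cap x)\in i(B_x)$.
Since $Y_x\in i(F)_w$, coherence gives $i(B_x)\in i(F_x)$.
Hence $B_x\in F_x$, proving the claim.

Enlarging $x_0$, we may assume that distinct members of $B$ have distinct
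intersections with $x_0$.
Now return to $\bbQ$ and $j$, and force below $q$.
By (\ref{large}), whenever $x_0\subseteq x\in I$ there is a $b\in j(B)$ with
$d^*\cap j(x)=b\cap j(x)$.
This $b$ is determined by $d^*\cap j(x_0)$, so it does not depend on $x$.
The sets $j(x)$ in question cover $z$, and therefore $d^*=b\cap z$.
In other words $z\in j(S)$, where
\[
S=\{y\in\calP\st\exists b\in B\,(d_y=b\cap y)\}.
\]
It follows that in $V$ the set $S$ meets every club.
Since $|B|<\la$ and the club filter on $\calP$ is $\la$-complete,
some member of $B$ is an ineffable branch.
\end{proof}

\section{Stationary reflection}\label{reflection}

For the rest of the article, suppose that $V$ satisfies the GCH and that
$\ka_1<\ka_2<\cdots$ are supercompact.
Assuming the GCH costs nothing in consistency strength, as the usual
iteration that forces it preserves supercompactness.
Let $\ka_0=\omega$, $\mu=\sup_n\ka_n$ and $\la=\mu^+$.

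Let $\bbP$ be the full support iteration of length $\omega$ that forces with
$\Col(\ka_n,{<}\ka_{n+1})$ at stage $n$, let $G$ be $\bbP$-generic, and let
$W=V[G]$.
This is the model of Magidor~\cite{Mag}.
We write $\bbP_n$ for the first $n$ stages and $G_n$ for the corresponding
generic.
Recall that for $n\geq1$, $\bbP_n$ is a $\ka_n$-c.c.\ subset of $V_{\ka_n}$, and
the tail $\bbP/G_n$ is ${<}\ka_n$-directed closed in $V[G_n]$.
In $W$ we have $\ka_n=\aleph_n$, $\mu=\aleph_\omega$ and
$\la=\aleph_{\omega+1}$, and the GCH holds.

The next lemma is Magidor's lifting argument.
We allow an extra closed forcing $\bbA$, which will be needed in
Section~\ref{sqsection}.

\begin{lemma}\label{lift}
Let $1\leq k<\omega$, let $\theta=\ka_k$ and $\ka=\ka_{k+1}$, and let $\nu$ be a
cardinal.
Suppose $\bbA$ is ${<}\theta$-closed in $W$ and $J$ is $\bbA$-generic over $W$.
Then some ${<}\theta$-closed forcing over $W[J]$ adds an elementary embedding
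$j:W\to M^*$ with $\crit(j)=\ka$ and $j(\ka)>\nu$, such that $M^*$ contains $J$
and $j\restr H_\nu^W$, and is closed under ${<}\theta$-sequences in the
extension.
\end{lemma}
\begin{proof}
We may assume that $\dot\bbA$ is forced to be ${<}\theta$-closed, that $\nu$ is
regular, and that $\bbP*\dot\bbA\in H_\nu$.
In $V$ let $j:V\to M$ witness that $\ka$ is $2^\nu$-supercompact.
Then
\[
j(\bbP_{k+1})\cong\bbP_{k+1}*\Col(\theta,[\ka,j(\ka))).
\]
In $M[G_{k+1}]$, the partial order $(\bbP/G_{k+1})*\dot\bbA$ is
${<}\theta$-closed and of size less than $j(\ka)$.
Let $H$ be generic for $\Col(\theta,[\ka,j(\ka)))$ over $W[J]$.
By Fact~\ref{absorb}, $M[G][J][H]=M[G^*_{k+1}]$ for some
$j(\bbP_{k+1})$-generic $G^*_{k+1}$ extending $G_{k+1}$.
As $j$ fixes the conditions of $\bbP_{k+1}$, it lifts to
$j:V[G_{k+1}]\to M[G^*_{k+1}]$.

Every ${<}\theta$-sequence of ordinals in $W[J][H]$ lies in $V[G_k]$, and hence
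in $M[G_k]$.
So $M[G^*_{k+1}]$ is closed under ${<}\theta$-sequences, and the tail
$j(\bbP/G_{k+1})$ is ${<}\theta$-closed in $W[J][H]$.
In $M[G^*_{k+1}]$ this tail is ${<}j(\ka)$-directed closed, and the pointwise
image of the tail of $G$ is a directed subset of it of size less than $j(\ka)$.
Force below a lower bound for this set, obtaining a $j(\bbP)$-generic $G^*$,
and lift to $j:W\to M^*=M[G^*]$.

The two steps together are ${<}\theta$-closed over $W[J]$, so $M^*$ is closed
under ${<}\theta$-sequences as before.
It contains $J$, and it computes $j\restr H_\nu^W$ from $j\restr H_\nu^V$, $G$
and $G^*$.
\end{proof}

\begin{thm}\label{magidor}
In $W$ the GCH holds, along with the following.
\begin{enumerate}
\item\label{WITP} $\ITP(\aleph_{\omega+1})$.
In particular, $\aleph_{\omega+1}$ has the tree property.
\item\label{WAP} $\AP_{\aleph_\omega}$.
\item\label{WSR} Every stationary subset of $\aleph_{\omega+1}$ reflects.
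\end{enumerate}
\end{thm}
Parts \ref{WAP} and \ref{WSR} are known, by the work of Magidor~\cite{Mag} and
Shelah~\cite{She}; we include their short proofs.
\begin{proof}
\ref{WITP}.
Given $\rho<\mu$ and $\nu\geq\la$, apply Lemma~\ref{lift} with $\bbA$ trivial
and $k\geq1$ such that $\ka_k>\rho$.
We obtain a $(\rho,\nu)$-embedding by a $\sigma$-closed forcing that adds no
$\rho$-sequences.
So Theorem~\ref{criterion} applies in $W$.

\ref{WAP}.
In $V$, write each $\be<\la$ as an increasing union $\bigcup_n X^\be_n$ with
$|X^\be_n|\leq\ka_n$.
In $W$, let $\langle a_\xi\st\xi<\la\rangle$ enumerate all subsets of the sets
$X^\be_n$.
Since $\mu$ is a strong limit, there is a club of limit ordinals $\de$ such that
for $\be<\de$ and $n<\omega$, all subsets of $X^\be_n$ are enumerated before
$\de$.
Fix such a $\de$.
If it has cofinality $\omega$ in $W$, any cofinal $\omega$-sequence is as
required, so suppose its cofinality in $W$ is $\ka_k$ with $k\geq1$.

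In $V$ we have $\cf(\de)\geq\ka_k$, so the final segments of $\de$ all belong
to some $\ka_k$-complete ultrafilter $\calU$.
For each $\al<\de$ there is an $n$ such that
$\{\be<\de\st\al\in X^\be_n\}\in\calU$, and a single $n$ works for all $\al$ in
some unbounded $A\subseteq\de$.
Thus every subset of $A$ of size less than $\ka_k$ in $V$ is contained in
$X^\be_n$ for some $\be<\de$.
The same is true in $W$, by the chain condition of $\bbP_k$ and the closure of
the tail.
So any cofinal subset of $A$ of order type $\ka_k$ is as required.

\ref{WSR}.
We may assume that the stationary set is contained in $\Cof(\ka_{k-1})$ for some
$k\geq1$.
By part~\ref{WAP} and Fact~\ref{APpres} it remains stationary after the
${<}\ka_k$-closed forcing of Lemma~\ref{lift}, with $\bbA$ trivial and
$\nu=\la$.
So it reflects by Lemma~\ref{reflect}.
\end{proof}

\section{Squares}\label{sqsection}

We now add square sequences to $W$.
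To lift an embedding through this forcing we shall have to thread the sequences,
and the forcing that does so is not $\sigma$-closed.
It will however be $\mu$-Baire, because the factors responsible for the failure
of closure are individually smaller than $\mu$.

Work in $W$.
Let $\Gamma_n=\Lim$ for $1\leq n<\omega$, and let $\Gamma_\omega$ be the class
of ordinals of uncountable cofinality.
None of the forcings below adds an $\omega$-sequence, so $\Gamma_\omega$ is
unambiguous.
For $1\leq n\leq\omega$, a condition in $\bbS_n$ is a sequence
$s=\langle C_\be\st\be\in(\ga(s)+1)\cap\Lim\rangle$, where
$\ga(s)<\aleph_{n+1}$ is zero or a limit ordinal, such that
\begin{itemize}
\item $C_\be$ is a club in $\be$ of order type at most $\aleph_n$, and
\item $C_\be\cap\al=C_\al$ for all $\al\in\lim(C_\be)\cap\Gamma_n$.
\end{itemize}
The order is end-extension.
For finite $n$ this is Jensen's forcing for $\square_{\aleph_n}$.
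It is $\sigma$-closed and $(\aleph_n+1)$-strategically closed, and every
condition has extensions of arbitrarily large length below $\aleph_{n+1}$; see
\cite[Section~6]{CFM01}.
The same arguments apply when $n=\omega$.
By the GCH, $|\bbS_n|=\aleph_{n+1}$.

Let $\bbS=\prod_{1\leq n\leq\omega}\bbS_n$, with full support, and let $K$ be
$\bbS$-generic over $W$.
We write $\langle C^n_\be\st\be\in\aleph_{n+1}\cap\Lim\rangle$ for the sequence
added at coordinate $n$.
For finite $n$ we factor $\bbS$ as $\bbS^{<n}\times\bbS^{\geq n}$, and $K$
accordingly.
The first factor has size at most $\aleph_n$ and the second is
$(\aleph_n+1)$-strategically closed, so every $\aleph_n$-sequence of ordinals in
$W[K]$ lies in $W[K^{<n}]$.
As $\bbS$ is also $\sigma$-closed and of size $\la$, it preserves cofinalities
and the GCH.

\begin{thm}\label{squares}
In $W[K]$ the GCH holds, along with the following.
\begin{enumerate}
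\item\label{Ksq} $\square_{\aleph_n}$ for every $n<\omega$,
$\usq_{\aleph_\omega}$, and $\AP_{\aleph_\omega}$.
\item\label{KITP} $\ITP(\aleph_{\omega+1})$.
In particular, $\aleph_{\omega+1}$ has the tree property.
\item\label{KSR} $\SR(\aleph_{\omega+1},\aleph_n)$ holds if and only if $n=0$.
\end{enumerate}
\end{thm}

Part~\ref{Ksq} is clear from the construction and Theorem~\ref{magidor}.
For the rest we need suitable generic embeddings.
Fix $k$ with $2\leq k<\omega$ and a cardinal $\nu>\la$, and let
$\theta=\ka_k$.
Until the end of the proof, $\aleph_n$ always means $\aleph_n^W$.

In $W[K^{\geq k}]$, for $k\leq n\leq\omega$, let $\bbT_n$ be the
\emph{threading} forcing, as in~\cite{CFM01}.
Its conditions are the closed bounded sets $t\subseteq\aleph_{n+1}$ of order type
less than $\theta$ such that $t\cap\al=C^n_\al$ for all
$\al\in\lim(t)\cap\Gamma_n$, ordered by end-extension.
Let $\bbT=\prod_{k\leq n\leq\omega}\bbT_n$, with full support.
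All conditions of $\bbT$ belong to $W$.
Note that a condition in $\bbT_n$ can be extended by putting any larger
ordinal below $\aleph_{n+1}$ on top.
Note also that $\bbT_\omega$ is $\sigma$-closed, since nothing is demanded of it
at points of countable cofinality.

If $s$ forces $\check t\in\dot\bbT$, say that $(s,t)$ is \emph{aligned at $n$}
when $\max t(n)=\ga(s(n))$.
We can align a pair at any chosen set of coordinates, leaving the others alone,
by lengthening $s(n)$ beyond $t(n)$ and then adding $\ga(s(n))$ to $t(n)$.
Suppose that $(s_\xi,t_\xi)$ for $\xi<\eta$ is a descending sequence of pairs
aligned at $n$, where $\eta<\theta$ is a limit ordinal, and that
$\ga=\sup_\xi\ga(s_\xi(n))$ is not attained.
Then $c=\bigcup_\xi t_\xi(n)$ is a club in $\ga$ of order type less than
$\theta$ which coheres with $\bigcup_\xi s_\xi(n)$ at the points of $\Gamma_n$.
So we obtain a lower bound at coordinate $n$, again aligned, by setting
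\begin{equation}\label{bound}
s(n)=\bigcup_{\xi<\eta}s_\xi(n)\cup\{(\ga,c)\},
\qquad t(n)=c\cup\{\ga\}.
\end{equation}
If the supremum is attained, the sequence is eventually constant at $n$.
Hence the pairs that are aligned everywhere form a ${<}\theta$-closed dense
subset of $\bbS^{\geq k}*\dot\bbT$.

A generic for $\bbT$ adds a club $c_n\subseteq\aleph_{n+1}$ at each coordinate,
all of whose proper initial segments lie in $W$ and have order type less than
$\theta$.

\begin{lemma}\label{sqlift}
In $W[K^{\geq k}]$ there is a $\bbT$-name $\dot\bbR$ for a $\sigma$-closed
partial order with the following property.
Forcing with $\bbQ=\bbT*\dot\bbR$ over $W[K]$ adds no
$\aleph_{k-1}$-sequences of ordinals, and adds an
$(\aleph_{k-1},\nu)$-embedding $j$ with domain $W[K]$.
Moreover, for $k\leq n\leq\omega$, the club that $j(C^n)$ assigns to
$\ga_n=\sup(j``\aleph_{n+1})$ is $j``c_n$.
\end{lemma}
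\begin{proof}
Apply Lemma~\ref{lift}, taking $\bbA$ to be the dense subset of
$\bbS^{\geq k}*\dot\bbT$ just described.
This gives a ${<}\theta$-closed forcing $\bbR_0$ that adds $j:W\to M^*$, with
critical point $\aleph_{k+1}$.
For $k\leq n\leq\omega$ let
\[
s^*(n)=\bigcup\{j(s(n))\st s\in K^{\geq k}\}\cup\{(\ga_n,j``c_n)\}.
\]
Then $s^*\in M^*$, and we claim that it is a condition in $j(\bbS^{\geq k})$.
We have $\ga_n<j(\aleph_{n+1})$, because $j(\aleph_{n+1})$ is regular in $M^*$
and greater than $\nu$.
The set $j``c_n$ is unbounded in $\ga_n$ and has order type at most
$\theta\leq j(\aleph_n)$.
If $\al<\aleph_{n+1}$ is a limit point of $c_n$, then $c_n\cap\al$ is a set in
$W$ of size below the critical point, so $j(c_n\cap\al)=j``(c_n\cap\al)$.
Thus $j$ is continuous at $\al$, which shows that $j``c_n$ is closed in
$\ga_n$.
If moreover $j(\al)\in j(\Gamma_n)$, then $\al\in\Gamma_n$, and
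$(j``c_n)\cap j(\al)=j(C^n_\al)$ is the club that $s^*(n)$ assigns to $j(\al)$.
This proves the claim.

Let $\bbR_1$ be $j(\bbS^{\geq k})$ below $s^*$.
In $M^*$ it is $\sigma$-closed and $(\theta+1)$-strategically closed.
Since $M^*$ is closed under ${<}\theta$-sequences, $\bbR_1$ is really
$\sigma$-closed and adds no ${<}\theta$-sequences.
Let $\bbR=\bbR_0*\dot\bbR_1$.
After forcing with $\bbQ$, the embedding lifts to $W[K^{\geq k}]$.
If we force over $W[K]$, then $K^{<k}$ is generic over the target model by the
product lemma, and since $\bbS^{<k}\in H_{\aleph_{k+1}}^W$ is fixed pointwise
and setwise by $j$, the embedding lifts further to $W[K]$.

It remains to check that $\bbQ$ adds no $\aleph_{k-1}$-sequences to $W[K]$.
We may obtain the final model from $W$ by forcing with $\bbS^{\geq k}*\dot\bbQ$,
then with $\bbS_{k-1}$, and then with $\bbS^{<k-1}$.
The first step adds no $\aleph_{k-1}$-sequences.
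Hence $\bbS_{k-1}$ remains $(\aleph_{k-1}+1)$-strategically closed, and adds
none either.
Since $|\bbS^{<k-1}|\leq\aleph_{k-1}$, any $\aleph_{k-1}$-sequence of ordinals
added by the last step has a name of size at most $\aleph_{k-1}$ contained in
$W$.
This name belongs to $W$, so the sequence belongs to $W[K]$.
\end{proof}

\begin{lemma}\label{sqBaire}
In $W[K]$, the partial order $\bbQ$ is $\mu$-Baire.
\end{lemma}
\begin{proof}
We show that Definition~\ref{Baire} is satisfied by every $N\prec H_\chi$ of
size $\mu$ with $\mu\subseteq N$ that contains $\bbQ$ and
$\langle\bbT_n\st k\leq n\leq\omega\rangle$.
For finite $n$ we have $|\bbT_n|<\mu$, and so $\bbT_n\subseteq N$.
Consequently:
\begin{itemize}
\item[$(*)$] if $(t,\dot r)\in\bbQ\cap N$, and $t'\leq t$ differs from $t$ at
only finitely many coordinates, all of them finite, then
$(t',\dot r)\in\bbQ\cap N$.
\end{itemize}

We argue by density in $W$.
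Suppose that $s_0\in\bbS$ forces that $\dot N$ is such a model, and that
$\dot p$ and $\langle\dot D_m\st m<\omega\rangle$ form a counterexample.
Let $\dot q_0=\dot p$.
We shall choose conditions $s_{m+1}\leq s_m$, sequences $t_{m+1}\in W$ and names
$\dot q_{m+1}$ such that
\begin{itemize}
\item $s_{m+1}$ forces that $\dot q_{m+1}\in\dot\bbQ\cap\dot N$ extends both
$\dot q_m$ and a member of $\dot D_m$, and has first coordinate $t_{m+1}$, and
\item for $k\leq n\leq k+m$, the pair $(s_{m+1},t_{m+1})$ is aligned at $n$ and
$\ga(s_{m+1}(n))>\ga(s_m(n))$.
\end{itemize}
Given $s_m$ and $\dot q_m$, take a name for an extension of $\dot q_m$ in
$\dot D_m$, and extend $s_m$ to decide the first coordinate of this extension.
Then align the resulting pair at the coordinates $k,\dots,k+m$, lengthening each
of them properly.
By $(*)$, the modified condition of $\bbQ$ is still forced to lie in $\dot N$,
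and we let $\dot q_{m+1}$ name it.

For each finite $n\geq k$, all but finitely many of the pairs $(s_m,t_m)$ are
aligned at $n$, so we may define $s(n)$ and $t(n)$ as in~(\ref{bound}).
For $n<k$ and for $n=\omega$, let $s(n)$ be any lower bound for the $s_m(n)$.
Then $s\in\bbS$ extends every $s_m$.
Let $t(\omega)$ be the closure of $\bigcup_m t_m(\omega)$.
Since $\bbT_\omega$ demands no coherence at points of countable cofinality,
$s$ forces that $t\in\dot\bbT$ is a lower bound for the $t_m$.

Now take a generic containing $s$.
The sequence $\langle q_m\st m<\omega\rangle$ lies in the extension by
$\bbS^{\geq k}$, as $\bbS^{<k}$ is $\sigma$-closed there.
The condition $t$ forces that its second coordinates form a descending sequence
in the $\sigma$-closed order $\dot\bbR$.
So the $q_m$ have a lower bound in $\bbQ$.
It extends $p$ and a member of every $D_m$, contrary to the choice of $s_0$.
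\end{proof}

\begin{proof}[Proof of Theorem~\ref{squares}]
Since $k$ and $\nu$ can be taken arbitrarily large, Lemmas~\ref{sqlift}
and~\ref{sqBaire} show that $W[K]$ satisfies the hypothesis of
Theorem~\ref{criterion}.
This gives part~\ref{KITP}.

For part~\ref{KSR}, we saw in Section~\ref{prelims} that $\usq_{\aleph_\omega}$
refutes $\SR(\la,\aleph_n)$ for $n>0$.
So let $S\subseteq\la\cap\Cof(\omega)$ be stationary in $W[K]$.
By Lemma~\ref{reflect} it is enough to show that $\bbQ$ preserves its
stationarity.
Suppose $p$ forces that $\dot c$ is a club in $\la$.
Take $N\prec H_\chi$ as in Definition~\ref{Baire}, containing $\bbQ$, $p$ and
$\dot c$, such that $\de=N\cap\la$ belongs to $S$.
Let $\langle\de_m\st m<\omega\rangle$ be cofinal in $\de$.
For each $m$, the conditions in $\bbQ\cap N$ that force $\dot c$ to meet the
interval $(\de_m,\de)$ are dense below $p$ in $\bbQ\cap N$.
Hence some $q\leq p$ forces $\de\in\dot c$.
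\end{proof}

This argument gives reflection points of cofinality $\aleph_k$, for any
$k\geq2$.
We mention this because the introduction of~\cite{CFM03} announces that square
at every $\aleph_n$ yields a stationary subset of
$\aleph_{\omega+1}\cap\Cof(\omega)$ that does not reflect at such points.
The theorem on which that announcement rests later appeared as
\cite[Theorem~3.5]{CFM04}, with a coherence property weaker than that of square
(see the discussion in~\cite{Lev}), and the announced consequence fails in
$W[K]$.

The restriction to uncountable cofinalities in $\usq_{\aleph_\omega}$ cannot be
dropped, since $\square_{\aleph_\omega}$ gives an Aronszajn tree.
Under the GCH one obtains such a tree even if clubs are assigned only to
the points of large cofinality and to the limit points of their clubs, provided
that they cohere at all limit points; see \cite[Theorem~3]{BDS} and
\cite[Section~3]{HM}.
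At other cardinals, on the other hand, the tree property at
$\aleph_{\omega+1}$ puts no obstacle in the way of square.

\begin{cor}\label{everywhere}
If the existence of $\omega$ many supercompact cardinals is consistent, then so
is the conjunction of the GCH, $\AP_{\aleph_\omega}$, $\usq_{\aleph_\omega}$,
the tree property at $\aleph_{\omega+1}$, and $\square_\al$ for every infinite
cardinal $\al\neq\aleph_\omega$.
\end{cor}
\begin{proof}
Over $W[K]$, perform the reverse Easton iteration that uses Jensen's forcing for
$\square_\al$ at every cardinal $\al\geq\la$, as in \cite[Section~3]{BTF}.
It preserves cofinalities and the GCH.
Being $(\la+1)$-strategically closed it adds no subset of $\la$, and so no new
tree on $\la$.
\end{proof}

\section{Narrow systems}\label{narrow}

A \emph{system} of height $\la$ consists of disjoint nonempty levels, indexed by
an unbounded subset of $\la$, and a family $\calR$ of strict partial orders on
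their union.
Each order must increase the level and must linearly order the predecessors of
any point, and any two levels must contain points that are related by some
member of $\calR$.
The system is \emph{narrow} if for some $\rho$ with $\rho^+<\la$, the family
$\calR$ and all the levels have size at most $\rho$.
A \emph{cofinal branch} is a chain for one member of $\calR$ that meets
unboundedly many levels.
The \emph{narrow system property} at $\la$ says that every narrow system of
height $\la$ has a cofinal branch.

Lambie-Hanson~\cite{LH} observed that this property is an ingredient in all the
known proofs of the tree property at successors of singular cardinals, and
asked whether the tree property can hold there without it.

\begin{thm}\label{nonsp}
In $W[K]$ there is a system of height $\aleph_{\omega+1}$, with one point on each
level and at most $\aleph_1$ relations, that has no cofinal branch.
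Hence $\ITP(\aleph_{\omega+1})$ does not imply the narrow system property at
$\aleph_{\omega+1}$.
\end{thm}
\begin{proof}
Work in $W[K]$, and let $n$ range over the positive integers.
We use Todorcevic's walks~\cite{Tod} along the sequences $C^n$.
Set $C^n_{\al+1}=\{\al\}$, and for $\xi\leq\al<\aleph_{n+1}$ let $w_n(\xi,\al)$
be the number of steps in the walk from $\al$ down to $\xi$.
That is, $w_n(\al,\al)=0$, and for $\xi<\al$,
\[
w_n(\xi,\al)=1+w_n(\xi,\min(C^n_\al\smallsetminus\xi)).
\]
For $\al,\be<\aleph_{n+1}$ let
\[
e_n(\al,\be)=\sup\{|w_n(\xi,\al)-w_n(\xi,\be)|\st\xi<\min(\al,\be)\}.
\]

We recall why $e_n(\al,\be)$ is finite.
For any limit ordinal $\eta$ and any $\al\geq\eta$, the difference
$w_n(\xi,\al)-w_n(\xi,\eta)$ is constant for all large $\xi<\eta$.
If $\al=\eta$ or $\eta\in\lim(C^n_\al)$, this holds by coherence.
Otherwise, for all large $\xi<\eta$ the walk from $\al$ begins with a step to
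$\min(C^n_\al\smallsetminus\eta)$, and we use induction on $\al$.
Thus $w_n(\xi,\al)-w_n(\xi,\be)$ is eventually constant below each limit
$\eta\leq\min(\al,\be)$, and there can be no least ordinal below which it is
unbounded.
Directly from the definition we also have
\begin{equation}\label{triangle}
e_n(\al,\be)\leq e_n(\al,\ga)+e_n(\ga,\be)
\quad\text{whenever }\min(\al,\be)\leq\ga.
\end{equation}

By the GCH there is a sequence $f=\langle f_\al\st\al<\la\rangle$ that is
increasing and cofinal in $\prod_n\aleph_{n+1}$ under eventual domination.
For each sequence $g$ of positive integers, let $\al\mathrel{R_g}\be$ if
$\al<\be<\la$ and
\[
\sup_n\frac{e_n(f_\al(n),f_\be(n))}{g(n)}<\infty.
\]
By (\ref{triangle}), $R_g$ is transitive and linearly orders the predecessors of
any point.
Any two ordinals below $\la$ are related by some $R_g$, and there are
$\aleph_1$ sequences $g$.
So we have a system of the required form.

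Suppose that some unbounded $I\subseteq\la$ is a chain for $R_g$.
Force with the partial order $\bbQ$ of Lemma~\ref{sqlift}, for $k=2$, and let
$j$ and the ordinals $\ga_n$ be as there; from now on $n\geq2$.
Take $\be\in j(I)$ above $\sup(j``\la)$, and let $u=j(f)_\be$.
For every $\al\in I$, the ordinals $j(\al)$ and $\be$ are related by $j(R_g)$,
and $j(f_\al(n))<u(n)$ for all large $n$.
Let $h(n)=g(n)+j(e_n)(u(n),\ga_n)$.
Since $j(g)=g$, it follows from (\ref{triangle}) that
\begin{equation}\label{close}
\sup_n\frac{j(e_n)(j(f_\al(n)),\ga_n)}{h(n)}<\infty
\quad\text{for every }\al\in I.
\end{equation}
As $\bbQ$ adds no reals, some condition $(t,\dot r)$ forces (\ref{close}) for a
particular $h\in W[K]$.

Let $\xi_n=\sup(t(n))+1$, and choose $\al\in I$ such that $f_\al(n)>\xi_n$ for
all large $n$.
For each such $n$, extend $t(n)$ by putting $f_\al(n)+nh(n)$ on top.
Below the resulting condition, the club assigned to $\ga_n$ is $j``c_n$, and its
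least element above $j(\xi_n)$ is $j(f_\al(n))+nh(n)$.
So the walk from $\ga_n$ to $j(\xi_n)$ first steps to this ordinal, and then
takes $nh(n)$ further steps to reach $j(f_\al(n))$.
Therefore
\[
j(e_n)(j(f_\al(n)),\ga_n)>nh(n)
\]
for all large $n$, contradicting~(\ref{close}).
\end{proof}

\begin{thebibliography}{99}

\bibitem{Adk}
W.~Adkisson,
\emph{Strong tree properties along many segments of successors of singulars},
preprint, arXiv:2608.07689, 2026.

\bibitem{BDS}
S.~Ben-David and S.~Shelah,
\emph{Souslin trees and successors of singular cardinals},
Ann. Pure Appl. Logic \textbf{30} (1986), 207--217.

\bibitem{BTF}
A.~D. Brooke-Taylor and S.-D. Friedman,
\emph{Subcompact cardinals, squares, and stationary reflection},
Israel J. Math. \textbf{197} (2013), 453--473; arXiv:1106.2490.

\bibitem{Cum}
J.~Cummings,
\emph{Iterated forcing and elementary embeddings},
Handbook of Set Theory (M.~Foreman and A.~Kanamori, eds.), Springer, 2010,
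pp.~775--883.

\bibitem{CFM01}
J.~Cummings, M.~Foreman, and M.~Magidor,
\emph{Squares, scales and stationary reflection},
J. Math. Log. \textbf{1} (2001), 35--98.

\bibitem{CFM03}
J.~Cummings, M.~Foreman, and M.~Magidor,
\emph{The non-compactness of square},
J. Symb. Log. \textbf{68} (2003), 637--643.

\bibitem{CFM04}
J.~Cummings, M.~Foreman, and M.~Magidor,
\emph{Canonical structure in the universe of set theory: part one},
Ann. Pure Appl. Logic \textbf{129} (2004), 211--243.

\bibitem{CFMRS}
J.~Cummings, S.-D. Friedman, M.~Magidor, A.~Rinot, and D.~Sinapova,
\emph{The eightfold way},
J. Symb. Log. \textbf{83} (2018), 349--371.

\bibitem{Eis}
T.~Eisworth,
\emph{Successors of singular cardinals},
Handbook of Set Theory (M.~Foreman and A.~Kanamori, eds.), Springer, 2010,
pp.~1229--1350.

\bibitem{FM}
L.~Fontanella and M.~Magidor,
\emph{Reflection of stationary sets and the tree property at the successor of a
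singular cardinal},
J. Symb. Log. \textbf{82} (2017), 272--291.

\bibitem{HS}
S.~Hachtman and D.~Sinapova,
\emph{The super tree property at the successor of a singular},
Israel J. Math. \textbf{236} (2020), 473--500; arXiv:1806.00820.

\bibitem{HM}
Y.~Hayut and M.~Magidor,
\emph{Destructibility of the tree property at $\aleph_{\omega+1}$},
J. Symb. Log. \textbf{84} (2019), 621--631; arXiv:1603.05526.

\bibitem{Kru}
J.~Krueger,
\emph{Namba forcing and no good scale},
J. Symb. Log. \textbf{78} (2013), 785--802.

\bibitem{LH}
C.~Lambie-Hanson,
\emph{Squares and narrow systems},
J. Symb. Log. \textbf{82} (2017), 834--859.
Questions are numbered as in arXiv:1510.04067.

\bibitem{Lev}
M.~Levine,
\emph{On compactness of weak square at singulars of uncountable cofinality},
J. Symb. Log., published online 2024; arXiv:2208.09380.

\bibitem{LM}
M.~Levine and H.~Mildenberger,
\emph{Good scales and non-compactness of squares},
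preprint, arXiv:2412.16071, 2024.

\bibitem{Mag}
M.~Magidor,
\emph{Reflecting stationary sets},
J. Symb. Log. \textbf{47} (1982), 755--771.

\bibitem{MS}
M.~Magidor and S.~Shelah,
\emph{The tree property at successors of singular cardinals},
Arch. Math. Logic \textbf{35} (1996), 385--404.

\bibitem{Nee}
I.~Neeman,
\emph{The tree property up to $\aleph_{\omega+1}$},
J. Symb. Log. \textbf{79} (2014), 429--459.

\bibitem{She}
S.~Shelah,
\emph{On successors of singular cardinals},
Logic Colloquium '78, North-Holland, 1979, pp.~357--380.

\bibitem{Sin}
D.~Sinapova,
\emph{The tree property at $\aleph_{\omega+1}$},
J. Symb. Log. \textbf{77} (2012), 279--290.

\bibitem{Tod}
S.~Todorcevic,
\emph{Walks on Ordinals and Their Characteristics},
Progress in Mathematics, vol.~263, Birkh\"auser, 2007.

\bibitem{Wei}
C.~Wei{\ss},
\emph{The combinatorial essence of supercompactness},
Ann. Pure Appl. Logic \textbf{163} (2012), 1710--1717.

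\end{thebibliography}

\end{document}
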